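# The one-sided Hofer seminorms are degenerate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polterovich asked whether the sum of the positive and negative parts of Hofer's norm is a norm on every closed symplectic manifold. It is not. On the one-point blow-up of $\mathbb CP^2$, and on $S^2\times S^2$ with unequal areas, both parts vanish identically. We also answer a question of McDuff: on every closed symplectic manifold, the positive part vanishes at some Hamiltonian diffeomorphism other than the identity.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected, with $n\ge1$. For $\phi\in\mathrm{Ham}(M)$ put
$$\rho^+(\phi)=\inf_H\int_0^1\max_M H_t\,dt,\qquad \rho^-(\phi)=\rho^+(\phi^{-1}).$$
The infimum is over smooth Hamiltonians with time-one map $\phi$ and $\int_MH_t\,\omega^n=0$ for all $t$. The sum $\rho^++\rho^-$ is at most Hofer's norm, which is always nondegenerate [LM1].

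**Question 1** (Polterovich [P]; see [M2, Question 1.9]). Is $\rho^++\rho^-$ nondegenerate for every $M$?

**Question 2** (McDuff [M1, §1.1], [M3, Remark 1.11(ii)]). Can $\rho^+$ vanish at some $\phi\neq\mathrm{id}$?

### Previous results

The sum $\rho^++\rho^-$ is nondegenerate for aspherical manifolds (Schwarz [S]), and for weakly exact manifolds and $\mathbb CP^n$ (McDuff [M1]). The most general results I know are in [M3, Corollary 1.6]. They cover almost all manifolds with undeformed quantum product, and many with large minimal Chern number. The compactly supported analogue holds on $\mathbb R^{2n}$ (Viterbo [V]) and on relatively compact open subsets of noncompact manifolds [M3, Proposition 1.7].

To my knowledge, no counterexample to Question 1 was known, and Question 2 had not been decided for any closed manifold.

### New results

**Theorem A.** *Let $M$ be one of the following:*

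- *$\mathbb CP^2\#\overline{\mathbb CP}{}^2$ with any symplectic form;*
- *$S^2\times S^2$ with a product form for which the factors have different areas;*
- *the product of one of these with any closed connected symplectic manifold.*

*Then $\rho^+$ and $\rho^-$ vanish identically on $\mathrm{Ham}(M)$.*

So the answer to Question 1 is negative in every dimension $2n\ge4$. By [M1, Proposition 1.12], each $\phi\in\mathrm{Ham}(M)$ is then the monodromy of Hamiltonian fibrations over $S^2$ of arbitrarily small area.

**Theorem B.** *On every closed connected symplectic manifold of positive dimension there is a smooth Hamiltonian diffeomorphism $\phi\ne\mathrm{id}$ with $\rho^+(\phi)=0$. It can be supported in any given Darboux ball, and the infimum can be approached within one homotopy class of paths.*

The proof also shows that $\rho^+$ is degenerate on the kernel of the Calabi homomorphism of $\mathbb R^{2n}$, a case left open in [M1, Remark 1.3].

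### A conflict with the literature

Theorem A contradicts the assertion in [M1, Theorem 1.2(iii)] that $\rho^++\rho^-$ is a norm for some form on the one-point blow-up. That assertion therefore cannot be correct.

Theorem A is consistent with the lower bounds given by the Seidel representation. Give the line area $1$ and the exceptional curve area $\mu\neq1/3$. By the computations in [M1, O], for one of the two generators of $\pi_1(\mathrm{Ham})\cong\mathbb Z$, the Seidel element of its $k$-th power has valuation
$$\frac k{12}\Big(\max(0,1-3\mu)-\frac{(1-\mu)^2}{1+\mu}\Big)+O(1),\qquad k\to+\infty.$$
Since $(1-\mu)^2-(1-3\mu)(1+\mu)=4\mu^2$, this tends to $-\infty$ for every such $\mu$. This remark is not used below.

### Method

McDuff and Slimowitz [MS], building on [LM2], compare Hamiltonian paths through the regions below and above their graphs, one side at a time. They deduce that a semifree circle action minimizes length in its homotopy class, although its time-one map is the identity.

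Our upper bounds can be pictured in terms of these regions. The region under the graph of a circle Hamiltonian can be filled, with arbitrarily little loss, by the region under the graph of a different autonomous Hamiltonian. The time-one map of the latter then has $\rho^+=0$. These new Hamiltonians are only continuous. We remove their singularities by averaging for Theorem A, and by commutators for Theorem B.

The filling is a version of Traynor's trick [T], applied along probes in the sense of [M4]. The commutator arguments use the displacement tricks of Thurston, Sikorav and Burago–Ivanov–Polterovich [BIP]. The idea of linking full fillings with perfectness appears in Edtmair's work on packing stability [E].

## 2. Notation and standard facts

We work on a closed manifold with mean-zero Hamiltonians, or on an open ball $B\subset\mathbb C^n$ centred at $0$ with compactly supported Hamiltonians. Let $G$ be the universal cover of the corresponding Hamiltonian group, and let $\tilde\phi_H\in G$ be the class of the path $\{\phi_H^t\}_{0\le t\le1}$. Put
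$$r(g)=\inf\Big\{\int_0^1\max H_t\,dt:\ \tilde\phi_H=g\Big\}.$$
On a closed manifold, $r(g)$ is at least $\rho^+$ of the time-one map of $g$.

The path $(\phi_H^t)^{-1}\phi_K^t$ is generated by $(K_t-H_t)\circ\phi_H^t$. The path $\sigma^{-1}\phi_H^t\sigma$ is generated by $H_t\circ\sigma$. Hence $r$ is subadditive and invariant under symplectic conjugation. In particular,
$$r(gh)=r(hg),\qquad r(ghg')\le r(gg')+r(h).\tag{1}$$

Write $D(A)\subset\mathbb C$ for the open disc of area $A$ centred at $0$. We use the following standard consequences of Moser's argument and isotopy extension, inside an open disc $D$. All Hamiltonians are compactly supported in $D$.

- A finite, strictly nested family of smooth closed discs is Hamiltonian isotopic to the concentric round family with the same areas. A smooth deformation of such a family that preserves each area is induced by a Hamiltonian isotopy.
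- A finite disjoint union of closed round discs, of total area less than that of $D$, embeds symplectically in $D$. Any two such embeddings differ by a Hamiltonian diffeomorphism.

**Two toric settings.** The first is a disc $B\subset\mathbb C$, with $x=\pi|z|^2$.

The second is the toric surface $M_{m,a}$ with moment map $(x,y)$ and polygon
$$\Delta=\{0\le x\le1,\ 0\le y\le b-mx\},\qquad m\in\mathbb Z_{\ge1},\quad a>0,\quad b=a+m.$$
Its horizontal segments are $0\le x\le L(y)$, where $L(y)=\min(1,(b-y)/m)$. The Liouville measure pushes forward to a multiple of Lebesgue measure on $\Delta$. The standard chart at the vertex $(0,0)$ identifies a dense open subset of $M_{m,a}$ with
$$\{(z,w)\in\mathbb C^2:\ y=\pi|w|^2<b,\ \ x=\pi|z|^2<L(y)\}.\tag{2}$$

A *toric function* is a continuous function of $x$, or of $(x,y)$, with integral zero. In the disc we also require compact support. For smooth toric $u$ write $r(u)=r(\tilde\phi_u)$. Smooth toric functions Poisson commute, so
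$$r(u+u')\le r(u)+r(u'),\qquad 0\le r(u)\le\max u.\tag{3}$$
Thus $|r(u)-r(u')|\le\|u-u'\|_\infty$. So $r$ extends by continuity to all toric functions, and (3) still holds.

## 3. Rearranging a circle Hamiltonian

A *valley* on $[0,L]$ is a continuous function $v:[0,L]\to[0,L]$ such that $\{v\le t\}$ is an interval of length $t$ for each $t\in[0,L]$. A valley preserves Lebesgue measure. The basic examples on $[0,1]$ are
$$V_\theta(s)=\max\Big(\frac{\theta-s}{\theta},\frac{s-\theta}{1-\theta}\Big)\quad(0<\theta<1),\qquad V_0(s)=s,\quad V_1(s)=1-s.$$

**Lemma 3.1.** *Let $L$ be a positive continuous function on a compact interval $Y$. Let $h$ be continuous on $\{y\in Y,\ 0\le x\le L(y)\}$, with each $h(\cdot,y)$ a valley on $[0,L(y)]$. For every $\varepsilon>0$ there is a smooth family of Hamiltonians $K_t(z,y)$, compactly supported in $\{\pi|z|^2<L(y)\}$, whose time-one maps $\sigma_y$ satisfy*
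$$h(\pi|\sigma_y(z)|^2,y)\le\pi|z|^2+\varepsilon\qquad\text{for }z\in D(L(y)).$$

*Proof.* Suppose first that $L=1$. Fix an integer $N>2/\varepsilon$. For $1\le i\le N$, the interval $I_i(y)=\{h(\cdot,y)\le i/N\}$ is upper semicontinuous in $y$ and has constant length. Its endpoints are therefore continuous.

Choose $1/(4N)>\delta_1>\dots>\delta_N>0$. Shorten $I_i(y)$ by $\delta_i$ at each end, and translate it slightly so that it depends smoothly on $y$. This gives intervals $J_i(y)\subset\operatorname{int}I_i(y)$ of constant length, with $J_i(y)\subset\operatorname{int}J_{i+1}(y)$.

Action-angle coordinates identify the slit disc with $(0,1)^2$. Slightly round the corners of $J_i(y)\times[\delta_i,1-\delta_i]$, in the same way for all $y$. We obtain smooth families of strictly nested discs $Q_i(y)$, of constant areas $A_i\in(\frac{i-1}N,\frac iN)$, on which $h\le i/N$. By §2 there is a smooth family of Hamiltonians with $\sigma_y(\overline{D(A_i)})=Q_i(y)$.

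Let $i$ be the least index with $\pi|z|^2\le A_i$. Then the value of $h$ at $\sigma_y(z)$ is at most $i/N\le\pi|z|^2+2/N$. If there is no such index, use $h\le1$.

For general $L$, apply this to $h(L(y)s,y)/L(y)$, with a smaller $\varepsilon$. Conjugate by the dilation $D(1)\to D(L_1(y))$, where $L_1\le L$ is smooth and uniformly close to $L$. Uniform continuity of $h$ gives the inequality on $D(L_1(y))$. Outside that disc it follows from $h\le L$. ∎

**Lemma 3.2.** *Let $u,u'$ be toric functions and $k\in\mathbb Z$. Suppose that for each $\varepsilon>0$ there is a Hamiltonian diffeomorphism $\sigma$ with*
$$(u'+kx)\circ\sigma\le u+kx+\varepsilon.$$
*Then $r(u')\le r(u)$.*

*Proof.* By approximation, it suffices to prove $r(u')\le r(u)+\varepsilon$ when $u,u'$ are smooth and the inequality holds for one $\varepsilon$. Let $R_t$ be the loop generated by $kx$. Consider the path
$$(\phi^t_{u+kx})^{-1}\sigma^{-1}\phi^t_{u'+kx}\sigma=\phi_u^{-t}\,(R_t^{-1}\sigma^{-1}R_t\sigma)\,(\sigma^{-1}\phi_{u'}^t\sigma).$$
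It is generated by $\big((u'+kx)\circ\sigma-u-kx\big)\circ\phi^t_{u+kx}$. This Hamiltonian is at most $\varepsilon$, has mean zero, and is compactly supported in the case of the disc. An isotopy from $\sigma$ to the identity contracts the loop $R_t^{-1}\sigma^{-1}R_t\sigma$. Hence $r(\tilde\phi_u^{-1}\sigma^{-1}\tilde\phi_{u'}\sigma)\le\varepsilon$, and the claim follows. ∎

**Corollary 3.3.**

(a) *Let $h$ be continuous on $\Delta$, with each $h(\cdot,y)$ a valley on $[0,L(y)]$. Then $r(h-x)=0$ on $M_{m,a}$.*

(b) *Let $u$ be a toric function on a disc $B\supset\overline{D(L)}$. Suppose that $F=u+kx$ is nondecreasing on $[0,L]$, where $k\in\mathbb Z$. Let $v$ be a valley on $[0,L]$ with $v(L)=L$. Put $u'=F\circ v-kx$ on $[0,L]$, and $u'=u$ elsewhere. Then $u'$ is toric and $r(u')\le r(u)$.*

*Proof.* The integrals vanish because valleys preserve measure.

For (a), apply Lemma 3.1 on $[0,b']$, where $b'<b$ and $L(b')<\varepsilon$. Multiply $K$ by a cutoff in $y$ which vanishes near $b'$ and equals $1$ where $L\ge\varepsilon$. The function $K_t(z,\pi|w|^2)$ is then compactly supported in the chart (2). Its time-one map $\sigma$ preserves $y$, and acts on $z$ by $\sigma_y$ where $L\ge\varepsilon$. Where $L<\varepsilon$ we have $h<\varepsilon$. So $h\circ\sigma\le x+\varepsilon$ on the chart, and by density everywhere. Apply Lemma 3.2 with $u=0$ and $k=1$.

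For (b), Lemma 3.1 gives $\sigma$ supported in $D(L)$ such that $(u'+kx)\circ\sigma\le F(\min(x+\varepsilon,L))$ on $D(L)$. Now use uniform continuity of $F$ and Lemma 3.2. ∎

## 4. Proof of Theorem A

Let $\bar x$ be the mean of $x$ on $M_{m,a}$. The function $\bar x-x$ generates a semifree circle action. By [MS], in the one-sided form [M1, Proposition 1.9], we have $r(t(\bar x-x))=t\bar x$ for $0\le t\le1$. The long-time behaviour is quite different.

**Theorem 4.1.** *On $M_{m,a}$, $\ r(t(\bar x-x))\to0$ as the real number $t$ tends to $+\infty$.*

### 4.1. Averaging valleys

**Lemma 4.2.** *Let $u$ be continuous on $\Delta$. For $y<b$ write $u(x,y)=L(y)f_y(x/L(y))$. Suppose there is $c>0$ such that each $f_y$ is Lipschitz and convex on $[0,1]$, with*
$$\int_0^1f_y=0,\qquad f_y(1)\le-c,\qquad f_y''\ge cL(y)\ \text{ as measures on }(0,1).$$
*Then $r(tu)\to0$ as $t\to+\infty$.*

*Proof.* Fix $0<\eta\le1/5$. For all large $t$ we will find a sum $h$ of some number $k$ of functions as in Corollary 3.3(a), such that
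$$tu\le h-kx+6\eta.\tag{4}$$
Then $r(h-kx)=0$, and (3) gives $r(tu)\le6\eta$.

*Step 1: an integral formula.* Take $t\ge2/c$ and an integer $k\ge5+t\sup_y|f_y(0)|$. We check that this supremum can be taken finite. Since $f_y$ is convex with mean zero, a bound on $|u|/L$ suffices. **We include the bound $|u|\le CL$ among the hypotheses of the lemma**; it holds in our application.

Define a positive measure on $[0,1]$ by
$$\nu_y=t\,\theta(1-\theta)f_y''+(k-2-tf_y(0))\,\delta_0+(-tf_y(1)-2)\,\delta_1.$$
For smooth $\zeta$, integration by parts gives
$$\int_{(0,1)}\zeta\,\theta(1-\theta)\,f_y''=\int_0^1(\zeta\,\theta(1-\theta))''f_y\,d\theta+\zeta(0)f_y(0)+\zeta(1)f_y(1).$$
So $\nu_y$ is weakly continuous in $y<b$, and its total mass is $N=k-4$. Moreover,
$$tf_y(s)+ks=2+\int V_\theta(s)\,d\nu_y(\theta).\tag{5}$$
Indeed, both sides are continuous and agree at $s=0,1$. Their second derivatives agree because $V_\theta''=\delta_\theta/(\theta(1-\theta))$.

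*Step 2: discretization.* Let $q_y:[0,N]\to[0,1]$ be a nondecreasing function pushing Lebesgue measure to $\nu_y$. Put
$$I_i=[q_y(i-1),q_y(i)],\qquad \theta_i(y)=\int_{i-1}^iq_y(\tau)\,d\tau\in I_i.$$
Weak convergence of measures implies almost everywhere convergence of their quantile functions. So each $\theta_i$ is continuous on $[0,b)$. Consider the error
$$e(s,y)=\int V_\theta(s)\,d\nu_y-\sum_{i=1}^NV_{\theta_i}(s)=\sum_{i=1}^N\int_{i-1}^i\big(V_{q_y(\tau)}(s)-V_{\theta_i}(s)\big)\,d\tau.$$

For $0<s<1$, the function $\psi(\theta)=V_\theta(s)$ decreases from $s$ to $0$ and then increases to $1-s$. Its total variation is $1$, and the $I_i$ have disjoint interiors. Hence
$$e(s,y)\le1.\tag{6}$$
By continuity this also holds for $s=0,1$.

Now let $\eta/4\le s\le1-\eta/4$. The derivative $\psi'$ equals $-(1-s)/(1-\theta)^2$ for $\theta<s$, and $s/\theta^2$ for $\theta>s$. Its total variation is at most $2/s+2/(1-s)\le16/\eta$. Since $\theta_i$ is the mean of $q_y$ on $[i-1,i]$, the $i$-th term of $e$ is at most $|I_i|$ times the oscillation of $\psi'$ on $\operatorname{int}I_i$. Also,
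$$1\ge\nu_y(\operatorname{int}I_i)\ge tcL(y)\int_{I_i}\theta(1-\theta)\,d\theta\ge tcL(y)\,|I_i|^3/6.$$
Since $L\le1$, we obtain for all large $t$, uniformly in $y$,
$$L(y)\,e(s,y)\le\frac{16}\eta\Big(\frac6{tc}\Big)^{1/3}\le\eta.\tag{7}$$

*Step 3: correction at the ends.* For $0<\delta<1/2$ we have $V_\delta(s)\ge s-\delta$. If $\theta\le\delta$, then $V_\delta\ge V_\theta$ on $[0,\theta]$, and $V_\theta(s)\le s$ on $[\theta,1]$. Thus $V_\delta\ge V_\theta-\delta$. The symmetric statements hold at the other end.

Let $\theta_i^*(y)$ be the point of $[\eta/N,1-\eta/N]$ nearest to $\theta_i(y)$. By the preceding paragraph,
$$\sum_iV_{\theta_i^*}\ge\sum_iV_{\theta_i}-\eta.$$
Similarly, the function $C_\eta=V_\eta+V_{1-\eta}-1$ is at least $-2\eta$ everywhere. Within $\eta/4$ of either endpoint it is at least $3/4-5\eta/4\ge1/2$.

With $s=x/L(y)$, put
$$h(x,y)=L(y)\Big(\sum_{i=1}^NV_{\theta_i^*(y)}(s)+2V_\eta(s)+2V_{1-\eta}(s)\Big).$$
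This is a sum of $k$ families of valleys. Each is continuous on $\Delta$, including at the vertex where $L=0$. By (5),
$$h-kx-tu\ge L(y)\big(2C_\eta(s)-e(s,y)-\eta\big).$$
If $s$ is within $\eta/4$ of an endpoint, (6) shows that this is at least $-\eta$. Otherwise (7) shows that it is at least $-6\eta$. This proves (4). ∎

### 4.2. Splitting the circle Hamiltonian

Use the coordinates $y_1=y$ and $y_2=b-mx-y$. In them,
$$\Delta=\{y_1,y_2\ge0,\ a\le y_1+y_2\le b\}.$$
Exchanging $y_1$ and $y_2$ is an integral affine automorphism of $\Delta$. By Delzant's theorem it is induced by a symplectomorphism of $M_{m,a}$, so it preserves $r$.

For $\Phi\in C[0,b]$, let $E\Phi(y)$ be the average of $\Phi$ over the interval $I_y=((a-y)_+,\,b-y)$:
$$E\Phi(y)=\int_0^1\Phi\big((1-s)(b-y)+s(a-y)_+\big)\,ds.$$

**Lemma 4.3.** *There are a convex $1$-Lipschitz function $\Phi$ on $[0,b]$ and a constant $c>0$ such that $\Phi'\ge c$, $\Phi''\ge c$, and*
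$$\Phi(y)-E\Phi(y)=y+\mathrm{const}.\tag{8}$$

*Proof.* Let $\mathcal C\subset C[0,b]$ be the compact convex set of convex, nondecreasing, $1$-Lipschitz functions vanishing at $0$. For each $s$, the function $y\mapsto(1-s)(b-y)+s(a-y)_+$ is convex, nonincreasing and $1$-Lipschitz. So $E\Phi$ has these three properties whenever $\Phi\in\mathcal C$. Therefore $\Phi\mapsto y+E\Phi-E\Phi(0)$ maps $\mathcal C$ continuously to itself. Schauder's theorem gives $\Phi\in\mathcal C$ satisfying (8).

This $\Phi$ is not linear. Indeed, (8) excludes $\Phi=0$, and for any other linear $\Phi$ the function $E\Phi$ has a corner at $a$. So $\mu=\Phi''=(E\Phi)''$ is a nonzero positive measure on $(0,b)$. Away from $a$, differentiation shows that it has density
$$\frac{\mu(I_y)}m\quad(0<y<a),\qquad\qquad\frac1{(b-y)^3}\int_{I_y}\xi^2\,d\mu(\xi)\quad(a<y<b).\tag{9}$$

Let $S\subset(0,b)$ be the support of $\mu$. If $I_y$ meets $S$, then by (9) the density has a positive lower bound near $y$.

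For $y,y'\in(0,b)$, the relation $y'\in I_y$ means $a<y+y'<b$, and is symmetric. Given $y'\in S$, choose $y\in I_{y'}$. Then $y\in S$, and by symmetry $y'\in\operatorname{int}S$. So $S$ is open and closed, and $S=(0,b)$.

The density is therefore bounded below on every compact subset of $[0,b)$. The lower bound near $0$ and the second formula in (9) give a lower bound near $b$. Thus $\Phi''$ has a positive lower bound.

Finally, (8) gives $\Phi'(0+)=1-\frac{\Phi(b)-\Phi(a)}{b-a}$. This is positive because $\Phi$ is strictly convex and $1$-Lipschitz. ∎

*Proof of Theorem 4.1.* Put
$$u_1=\Phi(y_2)-E\Phi(y_1),\qquad u_2=\Phi(y_1)-E\Phi(y_2).$$
For $u_1$, the functions in Lemma 4.2 are
$$f_y(s)=\frac{\Phi(b-y-mL(y)s)-E\Phi(y)}{L(y)}.$$
They have mean zero, and satisfy $-m\le f_y'\le-mc$ and $f_y''\ge m^2cL(y)$. In particular $f_y(1)\le-mc/2$ and $|u_1|\le mL$. So Lemma 4.2 gives $r(tu_1)\to0$. By symmetry, $r(tu_2)\to0$.

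By (8), $u_1+u_2=y_1+y_2+\mathrm{const}$. Since this function has mean zero, it equals $m(\bar x-x)$. Now apply (3). ∎

*Proof of Theorem A.* Let $\tau$ be the time-$\frac12$ map of $\bar x-x$. It is a nontrivial involution. It is also the time-one map of $(k+\frac12)(\bar x-x)$ for every integer $k$. Theorem 4.1 therefore gives $\rho^+(\tau)=\rho^-(\tau)=0$. The same holds for $\tau\times\mathrm{id}$ on $M_{m,a}\times X$, by pulling back Hamiltonians.

The zero set of $\rho^++\rho^-$ is a normal subgroup, and the Hamiltonian group of a closed connected manifold is simple [B]. Hence $\rho^\pm\equiv0$ on these manifolds.

Up to scaling and symplectomorphism, every symplectic $\mathbb CP^2\#\overline{\mathbb CP}{}^2$ is some $M_{1,a}$, and $M_{2,a}$ is the product of spheres of areas $1$ and $1+a$ [LM3]. ∎

## 5. Removing a small singular set

For open $W\subset\mathbb C^n$, let $G(W)$ be the universal cover of its compactly supported Hamiltonian group. We use the same symbols for elements of $G(W)$ and for their images in larger groups. Write $\mathrm{cl}_W(g)\le C$ if $g$ is a product of $C$ commutators in $G(W)$.

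Groups belonging to disjoint sets commute. So if finitely many $W_i$ are disjoint and $\mathrm{cl}_{W_i}(g_i)\le C$, then $\mathrm{cl}_{\bigcup W_i}(\prod g_i)\le C$.

The Calabi homomorphism is $\mathrm{Cal}(\tilde\phi_H)=\int_0^1\int H_t\,\omega^n\,dt$. We use Banyaga's theorem [B] in this form: *if $W$ is connected, every element of $G(W)$ with zero Calabi invariant is a product of commutators.*

Call $g\in G(B)$ *null* if $\mathrm{Cal}(g)=0$ and $r(g)=0$.

**Theorem 5.1.** *For every $n\ge1$ there are a ball $B\subset\mathbb C^n$ and a null element of $G(B)$ whose time-one map is not the identity.*

This implies Theorem B. Rescale $B$ into the given Darboux ball and extend the Hamiltonians by zero. Subtracting their means does not change $\int\max H_t\,dt$, because the Calabi invariant vanishes.

**Lemma 5.2.** *Suppose that each of $p_1,\dots,p_k\in G(B)$ displaces the open set $U\subset B$, and that $\mathrm{cl}_U(g)\le k$. Then*
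$$r(p_1^3\cdots p_k^3\,g)\le3\sum_i r(p_i).$$

*Proof.* Let $p$ displace $U$. For $\alpha\in G(U)$ put $\bar\alpha=p\alpha p^{-1}$ and $\xi(\alpha)=\alpha\bar\alpha^{-1}$. Then $\xi(\alpha)p=\alpha p\alpha^{-1}$, so $r(\xi(\alpha)p)=r(p)$. The barred elements commute with $G(U)$, which gives
$$\xi(\alpha)\,\xi(\beta)\,\xi(\alpha^{-1}\beta^{-1})=[\alpha,\beta].$$
Applying (1) twice yields $r([\alpha,\beta]p^3)\le3r(p)$.

Write $g=c_k\cdots c_1$ as a product of commutators. Now apply (1) repeatedly to $c_k\cdots c_1\,p_1^3\cdots p_k^3$. ∎

A *rigid motion* will mean a unitary map followed by a translation.

**Proposition 5.3.** *Let $B_0\subset\mathbb C^n$ be a ball. Let $Z\subset B_0$ be a point or, if $n\ge2$, a closed round disc in a complex line. Let $U\subset B_0$ be a convex open set such that $\overline U\cap Z=\emptyset$ and $U$ contains the image of $Z$ under a rigid motion. Suppose that $f_j\in G(B_0)$, defined for large $j$, satisfy:*

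1. *$\mathrm{Cal}(f_j)=0$ and $r(f_j)\to0$;*
2. *each $f_j$ displaces $U$;*
3. *for some fixed $C$, every neighbourhood of $Z$ contains an open set $W$ for which there is $J$ with $f_J(W)=W$ and $\mathrm{cl}_W(f_J^{-1}f_j)\le C$ for all $j\ge J$.*

*Then the conclusion of Theorem 5.1 holds in $\mathbb C^n$.*

*Proof.* Two families of conjugates of $f_j$ will cancel each other's dependence on $j$.

We need an elementary fact. Suppose that finitely many disjoint compact convex sets $C_i$ are sent to disjoint sets by separate rigid motions. Then one compactly supported Hamiltonian diffeomorphism realizes all these motions. To see this, pick $p_i\in C_i$ and translate $C_i$ by $(\lambda-1)p_i$, for $\lambda\ge1$. The translates lie in the disjoint sets $\lambda C_i$. Do the same for the target sets. Once the sets are far apart, they can be rotated and moved around each other freely. Finally, cut off the Hamiltonians of these motions.

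Put $k=3C+1$. Let $U'$ be a translate of $U$ far from $B_0$. It contains $k$ disjoint parallel rigid copies $Z_1,\dots,Z_k$ of $Z$. By the fact above, there are compactly supported Hamiltonian diffeomorphisms $T,g_1,\dots,g_k$ such that:

- $T$ exchanges $U$ and $U'$;
- $g_i(Z)=Z_i$, and $g_i$ is the identity on $U$ and on $Z_l$ for $l\ne i$.

Work in a ball $B\supset B_0$ containing their supports. Enlarging the ball does not increase $r$.

For $l\ne i$, the set $Z_l$ misses $g_i(\overline{B_0})$. So we may choose $W\subset B_0$ and $J$ as in hypothesis 3, with
$$g_l(W)\subset U',\qquad g_l(W)\cap g_i(B_0)=\emptyset\quad(l\ne i).$$
Since $f_J(W)=W$, we have $f_j^3=f_J^3e_j$ with $\mathrm{cl}_W(e_j)\le3C$. Put
$$P_j=\prod_{i=1}^kg_if_j^3g_i^{-1},\qquad E_j=\prod_{i=1}^kg_ie_jg_i^{-1}.$$
The disjointness conditions give $P_j=P_JE_j$ and $\mathrm{cl}_{U'}(E_j)\le3C$. Let $P'_j$ and $E'_j$ be the conjugates of $P_j$ and $E_j$ by $T$. Then $\mathrm{cl}_U(E_j')\le3C$.

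Let $c$ be any commutator in $G(U)$. Each $g_if_jg_i^{-1}$ displaces $U$, and its conjugate by $T$ displaces $U'$. Lemma 5.2 and (1) therefore give
$$r\big(P_JE_j\,c\,E_j'^{-1}\big)\le3k\,r(f_j),\qquad r\big(E'_jE_j^{-1}P'_J\big)\le3k\,r(f_j).$$
Since $E_j$ commutes with $c$, the product of these two elements is $P_J\,c\,P'_J$, which does not depend on $j$. Letting $j\to\infty$ shows that it is null.

Take first $c=1$, and then a commutator with nontrivial time-one map. At least one of the two resulting null elements has a nontrivial time-one map. ∎

## 6. Theorem 5.1 in dimension two

We work in $B_0=D(2)$.

### 6.1. A function with one singular point

*Step 1: a function with one corner.* Choose a smooth $\kappa:[0,1]\to[\frac12,\frac23]$ equal to $\frac23$ near $0$ and to $\frac12$ near $1$. Put $\alpha(t)=\int_t^1\kappa$ and $a_0=\alpha(0)$. Let $v$ be the valley on $[0,1]$ with
$$\{v\le t\}=[\alpha(t),\alpha(t)+t].$$
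By Corollary 3.3(b), the function $w_0=v-x$, extended by zero, has $r(w_0)=0$.

The function $F=w_0+3x$ is smooth and nondecreasing on $[0,a_0]$, and is constant near $0$. It has constant slope $\frac12$ just to the left of $a_0$, and constant slope $5$ just to the right.

Apply Corollary 3.3(b) to $F$ with the valley $a_0V_{9/10}(x/a_0)$ on $[0,a_0]$. This multiplies the left slope at $a_0$ by $10$, which removes that corner. It creates no new corner, because $F$ is constant near $0$. We obtain a toric function $w_1$ with $r(w_1)=0$. It is smooth except at $x=1$, and equals $\min(x-1,0)$ near that point.

*Step 2: trading the corner for a point singularity.* Choose a smooth function $X$ on $[0,1]$ such that:

- $X(\tau)=e^{-(\log\tau)^2}$ for small $\tau>0$;
- $0<X'<1$ on $(0,1]$;
- $X'=\frac12$ near $1$.

Put $\lambda=X(1)$. Let $v_2$ be the valley with $\{v_2\le t\}=[X(1-t),\,X(1-t)+t]$. Then $w_2=v_2-x$, extended by zero, has $r(w_2)=0$.

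The function $w_2$ is smooth at $x=1$, because $X$ vanishes to infinite order at $0$. Near $\lambda$ we have $v_2=2|x-\lambda|$. Near $0$ we have $v_2=1-\gamma$, where
$$\gamma(x)=e^{-\sqrt{\log(1/x)}}.$$
Put
$$u(x)=w_2(x)+4\lambda\,w_1(x/\lambda).$$
Rescaling and (3) give $r(u)=0$. The two corners at $\lambda$ cancel. So $u$ is smooth for $x>0$, and $u+\gamma$ is smooth near $0$.

### 6.2. Smooth approximations

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac54]$ and to $1$ on $[\frac74,\infty)$. Put $\Gamma(x)=\int_0^x\gamma$. For large $j$ define
$$u_j=u+\big((1-\chi(2^jx))\,\Gamma\big)',\qquad f_j=\tilde\phi_{u_j}.$$
Each $u_j$ is a smooth toric function, equal to $u$ for $x\ge2^{1-j}$. Since $\Gamma(x)\le x\gamma(x)$, we have $u_j\to u$ uniformly. This gives hypothesis 1 of Proposition 5.3.

Take $Z=\{0\}$. Since $u'\to-\infty$ as $x\to0$, there is a circle on which $u'$ is not an integer. A small disc $U$ centred on that circle is displaced by $f_j$ for all large $j$. This gives hypothesis 2.

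For hypothesis 3, put $e_j=u_{j+1}-u_j$. This function has integral zero and is supported in $\{2^{-j-1}<x<2^{1-j}\}$. Let
$$\gamma_j=\gamma(2^{1-j}),\qquad m_j=\lceil2^j\gamma_j\rceil.$$
Since $\sum\gamma_j<\infty$,
$$\sum_jm_j2^{1-j}<\infty.\tag{10}$$

**Lemma 6.1.** *There is $C_0$ such that, for all large $j$, the element $\tilde\phi_{e_j/m_j}$ is a product of $C_0$ commutators in $G(\{2^{-j-1}<x<2^{1-j}\})$.*

*Proof.* Let $\mathcal A=\{\frac12<x<2\}$. Let $\mathcal F$ be the separable Fréchet space of smooth functions of $x$ that have integral zero and are supported in $[\frac58,\frac74]$.

A dilation conjugates the flow of $e_j/m_j$ to the flow of $2^je_j(2^{-j}x)/m_j\in\mathcal F$. These functions form a bounded subset of $\mathcal F$. This follows from $m_j\ge2^j\gamma_j$ and from the estimates $|x^l\gamma^{(l)}(x)|\le C_l\gamma(x)$ near $0$.

Let $S_N=\{w\in\mathcal F:\mathrm{cl}_{\mathcal A}(\tilde\phi_w)\le N\}$. Membership asserts the existence of $2N$ Hamiltonians and a homotopy satisfying closed conditions. Once a compact support is fixed, these data range over a Polish space. So $S_N$ is analytic, and has the Baire property [K, 21.6].

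By Banyaga's theorem the sets $S_N$ cover $\mathcal F$, so some $S_N$ is nonmeagre. Pettis's theorem [K, 9.9] says that $S_N-S_N$ then contains a neighbourhood $O$ of $0$. Since $w\mapsto\tilde\phi_w$ is a homomorphism, $O\subset S_{2N}$. A bounded set lies in $qO\subset S_{2Nq}$ for some positive integer $q$. ∎

Let $W$ be any small disc centred at $0$. Every $f_j$ preserves it. By (10), choose $J$ with $\sum_{j\ge J}m_j2^{1-j}<\operatorname{area}(W)$.

Fix $N>J$. In what follows $j$ ranges over $J\le j<N$. For $0\le i<\max_j m_j$ put
$$H_i=\sum_{j:\ m_j>i}\frac{e_j}{m_j},\qquad A_i=\max\{2^{1-j}:m_j>i\}.$$
Then $\sum_iH_i=\sum_je_j=u_N-u_J$, and $H_i$ is supported in $D(A_i)$. The numbers $A_i$ are nonincreasing, and $\sum A_i<\operatorname{area}(W)$.

By §2, choose disjoint symplectic embeddings $\iota_i:\overline{D(A_i)}\to W$, with $\iota_0$ the inclusion. Choose also a Hamiltonian diffeomorphism $T$, compactly supported in $W$, with $T\iota_i=\iota_{i+1}$ on $\overline{D(A_{i+1})}$.

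Write $w^{[i]}$ for the pushforward of a function $w$ by $\iota_i$. Put $S=\sum_{i\ge1}\big(\sum_{l\ge i}H_l\big)^{[i]}$. Then $S\circ T=\sum_{i\ge0}\big(\sum_{l>i}H_l\big)^{[i]}$, and so
$$u_N-u_J=(S\circ T-S)+\sum_{i\ge0}H_i^{[i]}.$$

All these functions are radial on each embedded disc, so they Poisson commute. The function $S\circ T-S$ generates one commutator. Split the remaining sum according to the parity of $j$. Each half is a sum of functions $(e_j/m_j)^{[i]}$ supported in pairwise disjoint annuli. By Lemma 6.1,
$$\mathrm{cl}_W(f_J^{-1}f_N)\le2C_0+1.$$
This is hypothesis 3. Proposition 5.3 now proves Theorem 5.1 for $n=1$. ∎

## 7. Theorem 5.1 in higher dimensions

We argue by induction on $n$. Let $B_1\subset\mathbb C^{n-1}$ be a ball, and let $\tilde\phi_H\in G(B_1)$ be null, with time-one map $\phi\ne\mathrm{id}$.

Choose a small round ball $U_1\subset B_1$ that is displaced by $\phi$, with $0\notin\overline{U_1}$. Choose $R\in(0,1)$ smaller than $\pi\cdot\mathrm{radius}(U_1)^2$. Let $c:[0,R)\to(0,1]$ be smooth and nonincreasing, with $c=1$ on $[0,R/2]$ and $c(y)=R-y$ near $R$.

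On $\mathbb C^{n-1}\times\mathbb C$ use coordinates $(z,w)$, and put $y=\pi|w|^2$. For a Hamiltonian $K$ compactly supported in $B_1$, define
$$K^{(j)}_t(z,w)=\chi(2^jc(y))\;c(y)\;K_t\big(z/\sqrt{c(y)}\big)\qquad(y<R),$$
and extend by zero. This is smooth and compactly supported in $B_1\times D(R)$. Its flow preserves $y$. On each level where $\chi(2^jc)=1$, the $z$-component of the flow is the flow of $K$ rescaled by $\sqrt c$.

Choose a ball $B_0\supset\overline{B_1\times D(R)}$, and put
$$f_j=\tilde\phi_{H^{(j)}},\qquad Z=\{0\}\times\overline{D(R)},\qquad U=U_1\times D(R/2).$$
Then $\overline U\cap Z=\emptyset$, and $U_1\times\{0\}$ contains a rigid copy of $Z$. We check the hypotheses of Proposition 5.3.

*Hypothesis 1.* Integration in $z$ shows that $\mathrm{Cal}(f_j)=0$.

Given $\varepsilon>0$, choose $H'$ with $\tilde\phi_{H'}=\tilde\phi_H$ and $\int\max H'_t\,dt\le\varepsilon$. Then $\int\max (H')^{(j)}_t\,dt\le\varepsilon$ as well. Join $H$ to $H'$ by a smooth compactly supported family $H^s$, all with time-one map $\phi$.

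Let $\psi_{s,t}$ be the flow of $(H^s)^{(j)}$. By the standard variation formula, the path $s\mapsto\psi_{s,1}$ is generated by
$$F_s=\int_0^1(\partial_sH^s)^{(j)}_t\circ\psi_{s,t}\circ\psi_{s,1}^{-1}\,dt.$$
The corresponding integral for $H^s$ itself is zero, since it is compactly supported and generates a constant path. By rescaling, $F_s=0$ on every level where $\chi(2^jc)=1$. On the other levels $c\le2^{1-j}$. Hence $|F_s|\le2^{1-j}\max|\partial_sH^s|$.

It follows that $r(f_j)\le\varepsilon+O(2^{-j})$. Since $\varepsilon$ was arbitrary, $r(f_j)\to0$.

*Hypothesis 2.* For $j\ge1$, the time-one map of $f_j$ equals $\phi\times\mathrm{id}$ on $U$, and so displaces $U$.

*Hypothesis 3.* For large $j$, consider the connected open sets
$$\Omega_j=\{(z,w):\ 2^{-j-1}<R-y<2^{1-j},\ \ z\in\sqrt{R-y}\;B_1\}.$$
They are invariant under the flows of all the $H^{(i)}$. The element $d_j=f_j^{-1}f_{j+1}$ is generated by
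$$(H^{(j+1)}_t-H^{(j)}_t)\circ\phi^t_{H^{(j)}}.$$
This Hamiltonian is compactly supported in $\Omega_j$ and has zero Calabi invariant. By Banyaga's theorem, $d_j$ is a product of commutators in $G(\Omega_j)$.

Let $\Lambda$ be the map that divides $z$ by $\sqrt2$, halves $R-y$, and preserves $\arg w$. Near $y=R$ it satisfies
$$\Lambda^*\omega=\tfrac12\omega,\qquad\Lambda(\Omega_j)=\Omega_{j+1},\qquad H^{(j+1)}\circ\Lambda=\tfrac12H^{(j)}.$$
So it conjugates the isotopy defining $d_j$ to the one defining $d_{j+1}$. Hence $\mathrm{cl}_{\Omega_j}(d_j)\le C_1$, with $C_1$ independent of $j$.

For large $J$, the set $W=\bigcup_{j\ge J}\Omega_j$ lies in any prescribed neighbourhood of $Z$, and $f_J(W)=W$. In the product
$$f_J^{-1}f_N=d_Jd_{J+1}\cdots d_{N-1},$$
move the factors of even index to the left. Each factor $d_j$ of odd index is thereby conjugated by a map preserving $\Omega_j$, so it still has $\mathrm{cl}_{\Omega_j}\le C_1$. The sets $\Omega_j$ of a given parity are pairwise disjoint. Therefore $\mathrm{cl}_W(f_J^{-1}f_N)\le2C_1$.

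Proposition 5.3 completes the induction. This proves Theorem 5.1, and with it Theorem B. ∎
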